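\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Our}{\mathcal{O}^{\mathrm{ur}}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}

\title{Number Fields That Are $p$-Rational for Infinitely Many Primes and the Mod $p$ Leopoldt Conjecture in Families}
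\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every signature there are number fields that are $p$-rational for infinitely many primes $p$. To our knowledge, no example of unit rank at least two was known unconditionally, and no totally real example of degree at least three was known even under the $abc$ conjecture. We obtain these fields from an averaged form of the mod $p$ Leopoldt conjecture. More precisely, in a one-parameter family of fields with a parametrized system of units, and for any $\epsilon>0$, all but $O(H^{1/2+\epsilon})$ of the first $H$ members are $p$-rational for a set of primes of upper density at least $1-\epsilon$. The proof compares the size of an interpolation determinant with its divisibility by the primes at which two members of the family fail simultaneously.
\end{abstract}

\section{Introduction}\label{sec:intro}

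A number field $K$ is called \emph{$p$-rational} if the Galois group $G_{K,p}$ of its maximal pro-$p$ extension unramified outside $p$ is a free pro-$p$ group \cite{MN90}. If $p$ is odd and $K$ has signature $(r_1,r_2)$, this happens exactly when
\begin{equation}\label{eq:prat}
G_{K,p}^{\mathrm{ab}}\cong \Z_p^{r_2+1},
\end{equation}
see \cite[Introduction]{MR19}. Leopoldt's conjecture predicts the rank of the left-hand side, and \eqref{eq:prat} demands in addition that there be no torsion. For totally real $K$ and large $p$, it says that the $p$-adic regulator is divisible by no more than the obvious power $p^{[K:\Q]-1}$. Fields with this property are, for instance, the input for Greenberg's construction of Galois representations with open image \cite{Gre16}.

When $K$ is fixed and $p$ varies, one can ask whether $K$ is $p$-rational for
\begin{itemize}
\itemsep0em
\item[(F)] all but \emph{finitely} many primes,
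\item[(D)] a set of primes of \emph{density} one, or at least
\item[(I)] \emph{infinitely} many primes.
\end{itemize}
Gras conjectured that (F) holds for every number field \cite[Conj.~8.11]{Gra16}. B\"ockle, Guiraud, Kalyanswamy and Khare were led to (F) and (D) by the deformation theory of Galois representations, and speak of the \emph{mod $p$ Leopoldt conjecture} \cite{BGKK18}. It holds for $\Q$ and for imaginary quadratic fields. Once $K$ has a unit of infinite order, even (I) is a problem of the same kind as the infinitude of non-Wieferich primes.

Statement (I) was deduced from the generalized $abc$ conjecture by Ichimura for real quadratic fields \cite{Ich98}, and by Maire and Rougnant for imaginary $S_3$-extensions of $\Q$ as well \cite{MR19}. Unconditional results are very recent. After Matsusaka's non-vanishing theorem for finite zeta values \cite{Mat26}, Bachmann proved that there are infinitely many non-Wieferich primes \cite{Bac26}. Nishibuchi then showed that a positive proportion of primes are not Wall--Sun--Sun primes \cite{Nis26}, which gives (I) for $\Q(\sqrt5)$. These two theorems each concern a single Fermat quotient. In higher unit rank the quantity that must not vanish is a determinant of Fermat quotients, and we know of no field of unit rank at least two for which (I) has been proved. In this article we show that fields satisfying (I) exist in every signature.

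We work in families. Let $F\in\Z[z,x]$ be monic of degree $n$ in $x$, with discriminant $\Delta(z)\neq0$, and let $u_1,\dots,u_r\in\Z[z,x]$, where $r\geq1$, represent units of $\Z[z,x]/(F)$. We call these data a \emph{family}. The roots $\theta_1(z),\dots,\theta_n(z)$ of $F$ are Puiseux series at infinity, and we write $e_{ij}\in\Q$ for the exponent of the leading term of $u_i(z,\theta_j(z))$. The family is \emph{non-degenerate} if the $r\times n$ matrix $(e_{ij})$ has rank $r$.

For $t\in\Z$ put $A_t=\Z[x]/(F(t,x))$. We call a prime $p$ \emph{exceptional} for $t$ if the classes of $u_1(t,x),\dots,u_r(t,x)$ in $(A_t\otimes\Z_p)^\times$ modulo $p$-th powers are linearly dependent over $\F_p$. If $A_t\otimes\Q$ is a field of unit rank $r$, then it is $p$-rational at every large prime that is not exceptional, see Proposition~\ref{prop:criterion}. Our main estimate shows that exceptional primes are rare for most $t$.

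\begin{thm}\label{thm:family}
For every non-degenerate family there is a constant $C$ such that the following holds for all $H\geq3$.
\begin{enumerate}[(1)]
\item We have
\[
\limsup_{X\to\infty}\frac1{\pi(X)}\sum_{p\leq X}\#\{1\leq t\leq H: p\text{ is exceptional for }t\}\leq C H^{1-1/(8r^2+11)}.
\]
\item Let $0<\delta\leq1$. The number of integers $1\leq t\leq H$ whose exceptional primes have lower density at least $\delta$ is at most $C\,\delta^{-4r^2-5}H^{1/2}(\log H)^{r^2+1}$.
\end{enumerate}
\end{thm}

Here and below, densities of sets of primes are natural densities relative to all primes. The order of the limits matters: $H$ stays fixed while the primes grow, so that the theorem carries information about individual fields. Applied to families of the type introduced by Ankeny, Brauer and Chowla \cite{ABC56}, it gives the following.

\begin{thm}\label{thm:fields}
Let $r_1+r_2\geq2$, let $n=r_1+2r_2$, and let $\epsilon>0$. There are infinitely many number fields of signature $(r_1,r_2)$, with normal closure of Galois group $S_n$, that are $p$-rational for a set of primes of upper density at least $1-\epsilon$. In particular, these fields satisfy \textup{(I)} when $\epsilon<1$.
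\end{thm}

For example, the totally real cubic field defined by $x(x-1)(x-t)=1$ is $p$-rational for a set of primes of upper density at least $0.99$, for all but $O(H^{1/2}(\log H)^5)$ of the integers $6\leq t\leq H$.

Both theorems are unconditional. They do not establish (F) or (D) for any field. They also do not name a particular field satisfying (I), since the proof only bounds the number of parameters that can fail.

Several classical ideas enter the proof. We use an interpolation determinant in the sense of Laurent \cite{Lau94}, and show that it does not vanish by a Wronskian argument of Shidlovskii's type. Weighing contributions from many primes against an archimedean bound is the principle of Gallagher's larger sieve \cite{Gal71} and of the Chudnovskys' work on $p$-curvatures \cite{ChCh85}. The substitution $t\equiv z^p$ comes from Stepanov's method \cite{Ste69}, which Heath-Brown applied to the truncated logarithm \cite{HB96}. Frobenius congruences were combined with auxiliary polynomials by Dobrowolski \cite{Dob79}. What we add is an elimination between two members of the family. It turns the vanishing of two regulators modulo $p$ into a single algebraic relation among logarithms, of degree linear in $p$.

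\paragraph{Structure of the Paper.}
Section~\ref{sec:reductions} translates $p$-rationality into a condition on Fermat quotients and reduces Theorem~\ref{thm:family} to a bound for pairs of parameters, Proposition~\ref{prop:pairs}. In Section~\ref{sec:earlier} we compare our results with earlier methods. Section~\ref{sec:pairs} contains the proof of Proposition~\ref{prop:pairs}. The families needed for Theorem~\ref{thm:fields} are constructed in Section~\ref{sec:families}, which ends with some examples.

\section{Reductions of the Problem}\label{sec:reductions}

The first two statements of this section are standard. The first explains why exceptional primes are the only obstruction to $p$-rationality.

\begin{prop}\label{prop:criterion}
Let $K$ be a number field of unit rank $r$, and let $p$ be an odd prime that is unramified in $K$ and does not divide its class number. If $r$ units of $K$ are linearly independent in $(\OO_K\otimes\Z_p)^\times$ modulo $p$-th powers, then $K$ is $p$-rational.
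\end{prop}

\begin{proof}
Since $p$ is odd and unramified, $\OO_K^\times\otimes\Z_p$ is free of rank $r$ over $\Z_p$, and the pro-$p$ completion $U$ of $(\OO_K\otimes\Z_p)^\times$ is free of rank $[K:\Q]$. By assumption the map $\OO_K^\times\otimes\Z_p\to U$ has rank $r$ modulo $p$. Its cokernel is therefore free of rank $[K:\Q]-r=r_2+1$. As $p$ does not divide the class number, class field theory identifies this cokernel with $G_{K,p}^{\mathrm{ab}}$.
\end{proof}

Let $\Our$ be the ring of integers of the maximal unramified extension of $\Q_p$, and let $\sigma$ be its Frobenius automorphism. The \emph{Fermat quotient} of $a\in(\Our)^\times$ is
\[
q_p(a)=\frac1p\left(\frac{a^p}{\sigma(a)}-1\right)\bmod p\ \in\Fpb.
\]
This is a homomorphism to the additive group of $\Fpb$, so it vanishes on $p$-th powers.

\begin{lem}\label{lem:minor}
Suppose that $p\nmid\Delta(t)$ and that $p$ is exceptional for $t$. Then $\det\big(q_p(u_i(t,\vartheta_j))\big)_{1\leq i,j\leq r}=0$ for any roots $\vartheta_1,\dots,\vartheta_r\in\Our$ of $F(t,x)$.
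\end{lem}

\begin{proof}
Some product $\prod_i u_i(t,x)^{a_i}$, with not all $a_i$ divisible by $p$, is a $p$-th power in $A_t\otimes\Z_p$. Substituting $x=\vartheta_j$ gives $\sum_i a_iq_p(u_i(t,\vartheta_j))=0$ for every $j$.
\end{proof}

\begin{ex}
Take $F=x^2-zx-1$ and $u_1=x$. For $t=1$, the exceptional primes $p>5$ are the Wall--Sun--Sun primes, of which none is known. For $t=2$ the field is $\Q(\sqrt2)$, and $13$ and $31$ are exceptional \cite[\S4]{BGKK18}.
\end{ex}

We now fix a non-degenerate family. The letters $C,C_1,C_2,\dots$ denote positive constants that depend only on the family, and $C$ may change from line to line. Call an integer $d\geq1$ \emph{admissible} if it is not the difference of two complex roots of $\Delta$. This excludes finitely many $d$. Put
\[
\beta_X(t,d)=\frac1{\pi(X)}\#\{p\leq X: p\text{ is exceptional for both }t\text{ and }t+d\}.
\]

\begin{prop}\label{prop:pairs}
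Let $H\geq3$ and $0<\delta\leq1$, and let $X$ be sufficiently large in terms of $H$, $\delta$ and the family. Then for every admissible $d\leq H$,
\[
\#\{1\leq t\leq H:\beta_X(t,d)\geq\delta\}\leq C(\delta^{-2}\log H)^{2r^2+2}.
\]
\end{prop}

Granting this proposition, the main estimate follows from a second moment.

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Let $\mathcal B$ be a set of integers in $[1,H]$, and let $n_p$ count the $t\in\mathcal B$ for which $p$ is exceptional. The mean of $n_p^2$ over $p\leq X$ is a sum over pairs $(t,t')\in\mathcal B^2$ of the proportion of primes exceptional for both.

Fix $0<\delta'\leq1$. The pairs for which $|t-t'|$ is zero or not admissible contribute at most $CH$. The other pairs with proportion below $\delta'$ contribute at most $\delta'|\mathcal B|^2$. The remaining pairs are counted by Proposition~\ref{prop:pairs}, one difference at a time. By the Cauchy--Schwarz inequality we obtain, for all large $X$,
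\begin{equation}\label{eq:moment}
\Big(\frac1{\pi(X)}\sum_{p\leq X}n_p\Big)^2\leq\delta'|\mathcal B|^2+CH(\delta'^{-2}\log H)^{2r^2+2}.
\end{equation}

For (1), let $\mathcal B$ consist of all integers in $[1,H]$ and take $\delta'=H^{-1/(4r^2+5)}$. The mean of $n_p$ is then at most $CH^{1-1/(8r^2+10)}(\log H)^{r^2+1}$, which suffices.

For (2), let $\mathcal B$ be the set to be counted. The left-hand side of \eqref{eq:moment} is at least $\delta^2|\mathcal B|^2/4$ for large $X$. With $\delta'=\delta^2/8$ we get $\delta^2|\mathcal B|^2\leq CH(\delta^{-4}\log H)^{2r^2+2}$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
We may assume $\epsilon<1$. Take the family of Proposition~\ref{prop:families}, which has $r=r_1+r_2-1$ units. By Hilbert's irreducibility theorem \cite[Ch.~3]{Ser92}, for all $t\geq1$ outside a set of density zero, $K_t=A_t\otimes\Q$ is a field of signature $(r_1,r_2)$ whose normal closure has group $S_n$. By Theorem~\ref{thm:family}(2), after removing another set of density zero, the primes that are not exceptional for $t$ have upper density at least $1-\epsilon$.

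If $p\nmid\Delta(t)$, then $p$ is unramified in $K_t$ and $A_t\otimes\Z_p=\OO_{K_t}\otimes\Z_p$. So Proposition~\ref{prop:criterion} applies to all but finitely many of these primes. Each field arises from a set of $t$ of density zero, by Proposition~\ref{prop:families}(3). Hence we obtain infinitely many fields.
\end{proof}

\section{Earlier Approaches}\label{sec:earlier}

\subsection{Congruence Conditions on the Parameter}

For $p\nmid2\Delta(t)$, whether $p$ is exceptional for $t$ depends only on $t$ modulo $p^2$. A single computation therefore settles a whole arithmetic progression of parameters, at finitely many primes. Congruence arguments were used by Buchmann and Sands to prove Leopoldt's conjecture at a fixed prime in families of quintic fields \cite{BS88}. Ferri and Johnston found, for any finite set of primes, infinitely many totally real $S_3$-fields satisfying Leopoldt's conjecture at those primes \cite{FJ23}. One can also construct $p$-rational fields that depend on $p$, as in \cite{LG26}. In all of these results the field changes as the set of primes grows.

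\subsection{The $abc$ Conjecture}

Silverman's argument for non-Wieferich primes \cite{Sil88}, as adapted in \cite{Ich98,MR19}, produces at least $c\log X$ primes $p\leq X$ at which a suitable unit is not a local $p$-th power. This shows that the matrix of Fermat quotients is not zero. Its full rank follows only when the Galois action on the units leaves no other possibility, as for real quadratic fields and imaginary $S_3$-fields.

\subsection{Transcendence of $p$-adic Logarithms}

Brumer proved Leopoldt's conjecture for abelian fields \cite{Bru67}, and Waldschmidt showed that the Leopoldt defect of any field is at most half its unit rank \cite{Wal81}. A proof of the weak $p$-adic Schanuel conjecture, which would give Leopoldt's conjecture in general, has recently been announced by OpenAI, as reported in \cite{Ana26}. We do not use it. Such theorems say that the $p$-adic regulator is not zero, whereas $p$-rationality prescribes its exact valuation. Thus (I) does not follow from them even for real quadratic fields.

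\section{A Bound for Pairs of Parameters}\label{sec:pairs}

In this section we prove Proposition~\ref{prop:pairs}. We first describe the argument.

Modulo $p$ and $(z-t)^p$, the Fermat quotient of a unit at $t$ can be written as a sum of three terms. The first is an algebraic function of $z$, of degree $O(p)$, that is the same for all $t$. The second is, up to sign, the logarithm of the unit. The third is a multiple of $\eta_t=(z^p-t)/p$, over which we have no control. However, the corresponding quantity for $t+d$ differs from $\eta_t$ by a polynomial that does not depend on $t$. If $p$ is exceptional for both $t$ and $t+d$, we can therefore eliminate $\eta_t$.

This leaves two relations of degree $O(p)$ among $z$, $t$ and the logarithms: the one just obtained, and $t\equiv z^p$. They lower the rank modulo $p$ of a matrix of Taylor coefficients that has full rank in characteristic zero. The second relation holds for all primes and is not enough by itself. The first gains a further factor $s$, the degree in the logarithms, in the range of primes for which the rank drops. For large $s$, a non-zero minor is then divisible by more primes than its size allows.
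\medskip

We now fix notation. Choose an integer $t_0$ such that $\Delta$ has no zero, and the Puiseux series $\theta_j$ converge, on the half-plane $\Omega=\{\operatorname{Re}z>t_0\}$. We regard the $\theta_j$ as holomorphic functions on $\Omega$ and set
\[
u_{ij}(z)=u_i(z,\theta_j(z)),\qquad v_{ij}=u_{ij}'/u_{ij}.
\]
Then $zv_{ij}(z)\to e_{ij}$ as $z\to\infty$. We number the roots so that $\det(e_{ij})_{i,j\leq r}\neq0$. After enlarging $t_0$, we have on $\Omega$
\begin{equation}\label{eq:v}
|v_{ij}|\leq1\quad(i\leq r,\ j\leq n)\qquad\text{and}\qquad\det(v_{ij})_{i,j\leq r}\neq0.
\end{equation}

The $v_{ij}$ with $i,j\leq r$ generate a free $\Z$-module of some rank $f\leq r^2$, on which $v\mapsto\lim zv(z)$ is a non-zero homomorphism to $\Q$. Choose a basis whose last $f-1$ elements lie in the kernel of this homomorphism. The basis elements are logarithmic derivatives of monomials $\varepsilon_1,\dots,\varepsilon_f$ in the $u_{ij}^{\pm1}$. Write
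\begin{equation}\label{eq:c}
v_{ij}=\sum_{k=1}^fc_{ijk}\,\varepsilon_k'/\varepsilon_k,\qquad c_{ijk}\in\Z.
\end{equation}
The matrix $(c_{ij1})_{i,j\leq r}$ is a non-zero multiple of $(e_{ij})_{i,j\leq r}$, so $\gamma=\det(c_{ij1})\neq0$.

Fix $H\geq3$ and an admissible $d\leq H$. Put $m=2f$ and $\varepsilon_{f+k}(z)=\varepsilon_k(z+d)$ for $1\leq k\leq f$. For an integer $t\geq t_0+2$ define
\[
\lambda_{k,t}(y)=\log\frac{\varepsilon_k(t+y)}{\varepsilon_k(t)}\in y\CC\ps y,\qquad1\leq k\leq m.
\]

Let $s\geq2$ and $N\geq1$ be integers, and let $\nu=(n!)^2$. Suppose that $\mathcal T$ is a set of
\begin{equation}\label{eq:M}
M=(\nu+1)s^{m+2}
\end{equation}
integers in $[t_0+2,H]$. We consider the matrix $\mathcal M$ with the following rows and columns.
\begin{itemize}
\itemsep0em
\item The rows are indexed by $(t,l)$ with $t\in\mathcal T$ and $0\leq l<N$.
\item The columns are indexed by $(a,b,\alpha)$ with $0\leq a<sN$, $0\leq b<s$ and $\alpha\in\{0,\dots,s-1\}^m$. There are $J=s^{m+2}N$ of them.
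\end{itemize}
The corresponding entry is the coefficient of $y^l$ in
\[
(t+y)^a\,t^b\,\lambda_{1,t}(y)^{\alpha_1}\cdots\lambda_{m,t}(y)^{\alpha_m}.
\]
All entries lie in the Galois number field $L$ generated by the numbers $\theta_j(t)$ and $\theta_j(t+d)$, for $t\in\mathcal T$ and $j\leq n$.

\subsection{The Rank in Characteristic Zero}

Let $\mathcal K$ be the field generated over $\CC(z)$ by the functions $\theta_j(z)$ and $\theta_j(z+d)$. Its degree over $\CC(z)$ is at most $\nu$. We fix branches of the $\log\varepsilon_k$ on $\Omega$.

\begin{lem}\label{lem:independent}
The functions $\log\varepsilon_1,\dots,\log\varepsilon_m$ are algebraically independent over $\mathcal K$.
\end{lem}

\begin{proof}
Let $\mathcal K_0$ and $\mathcal K_d$ be the splitting fields of $F(z,x)$ and $F(z+d,x)$ over $\CC(z)$. Their finite branch points are among the roots of $\Delta(z)$ and $\Delta(z+d)$, respectively. These sets are disjoint because $d$ is admissible. Hence $\mathcal K_0\cap\mathcal K_d$ is unramified over the simply connected space $\CC$, and so equals $\CC(z)$.

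Suppose that $\prod_{k\leq m}\varepsilon_k^{a_k}$ is constant, with $a_k\in\Z$. Then $\prod_{k\leq f}\varepsilon_k^{a_k}$ lies in $\mathcal K_0\cap\mathcal K_d=\CC(z)$. This function and its inverse are integral over $\CC[z]$, so it is constant. By the choice of the $\varepsilon_k$ we get $a_1=\dots=a_f=0$, and then also $a_{f+1}=\dots=a_m=0$.

The divisors of $\varepsilon_1,\dots,\varepsilon_m$ on the compact Riemann surface of $\mathcal K$ are thus linearly independent over $\Z$, and therefore over $\CC$. Consequently every non-trivial $\CC$-linear combination of the forms $\mathrm d\varepsilon_k/\varepsilon_k$ has a non-zero residue, and has no primitive in $\mathcal K$. By Ostrowski's theorem \cite{Ost46}, if primitives of elements of $\mathcal K$ are algebraically dependent over $\mathcal K$, then a non-trivial $\CC$-linear combination of them lies in $\mathcal K$. The lemma follows.
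\end{proof}

\begin{prop}\label{prop:rank}
If $N$ is sufficiently large in terms of $s$ and $d$, then $\mathcal M$ has rank $J$.
\end{prop}

\begin{proof}
Write $Y=(Y_1,\dots,Y_m)$ and $R=s^{m+1}$. A linear relation among the columns is a non-zero polynomial $P\in\CC[z,w,Y]$, of degree less than $sN$ in $z$ and less than $s$ in each other variable, such that
\begin{equation}\label{eq:order}
P\big(z,t,\log\varepsilon(z)-\log\varepsilon(t)\big)\text{ vanishes to order at least $N$ at $z=t$, for all }t\in\mathcal T.
\end{equation}
Let $V\subset\CC[z,Y]$ be the $\CC$-span of all $P(z,w_0,Y+c)$ with $w_0\in\CC$ and $c\in\CC^m$. By Taylor's formula, $V$ is spanned by the $R$ polynomials $(\partial_w^b\partial_Y^\alpha P)(z,0,Y)$. In particular $\dim V\leq R$, and each $\partial/\partial Y_k$ acts on $V$ as a nilpotent endomorphism.

Extend $\partial=\mathrm d/\mathrm dz$ to $\mathcal K[Y]$ by $\partial Y_k=\varepsilon_k'/\varepsilon_k$. By Lemma~\ref{lem:independent}, the substitution $Y=\log\varepsilon$ identifies $\mathcal K[Y]$ with a differential ring of meromorphic functions on $\Omega$. Hence the Wronskian $W=\det(\partial^{i-1}P_j)$ of a basis $(P_j)$ of $V$ is not zero. The operator $\partial/\partial Y_k$ commutes with $\partial$, so it multiplies $W$ by its trace on $V$, which is zero. Thus $W\in\mathcal K$, and we may compute $W$ by setting $Y=0$ in each entry.

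By the Leibniz rule, each resulting entry is a $\CC$-linear combination of products $z^a\cdot(\partial^iY^\alpha)|_{Y=0}$ with $a<sN$, $i<R$ and $\alpha_k<s$. The second factors form a finite subset of $\mathcal K$ that depends only on $s$ and $d$. Let $B$ be the degree of a divisor bounding all their poles. Since $z$ has at most $\nu$ poles on the Riemann surface of $\mathcal K$, the function $W$ has at most $R(\nu sN+B)$ poles, and hence at most that many zeros.

On the other hand, the polynomial $P(z,t,Y)$ is non-zero for all but at most $s-1$ values of $t$. For each such $t\in\mathcal T$, condition \eqref{eq:order} gives a non-zero element of $V$ that vanishes to order at least $N$ at $t$. Completing it to a basis shows that $W$ vanishes there to order at least $N-R$. Therefore
\[
(M-s)(N-R)\leq R(\nu sN+B).
\]
By \eqref{eq:M} we have $M-s>\nu Rs$, so this is false for large $N$.
\end{proof}

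\subsection{Bounding a Minor}

We need the following explicit form of Eisenstein's theorem.

\begin{lem}\label{lem:eisenstein}
Let $t$ be an element of $\mathcal T$ or of $\mathcal T+d$. Then $\theta_j(t+\Delta(t)^2y)\in\OO_L\ps y$ for all $j$.
\end{lem}

\begin{proof}
Put $\Delta_0=\Delta(t)$ and $\vartheta=\theta_j(t)$, and write the series as $\vartheta+\Delta_0\xi$ with $\xi\in y\CC\ps y$. Expanding $F$ gives
\[
0=\Delta_0F_x(t,\vartheta)\,\xi+\Delta_0^2\,G(y,\xi),
\]
where $G$ is a polynomial over $\OO_L$ in the ideal generated by $y$ and $\xi^2$. The number $F_x(t,\vartheta)$ divides $\Delta_0$ in $\OO_L$. So $\xi$ equals $G(y,\xi)$ times an element of $\OO_L$, and its coefficients are integral by induction.
\end{proof}

\begin{prop}\label{prop:size}
Let $\mathcal D$ be a $J\times J$ minor of $\mathcal M$. There is an integer $Q\geq1$ such that $Q\mathcal D\in\OO_L$ and every conjugate of $Q\mathcal D$ has absolute value at most $\exp(C_1JsN\log H)$.
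\end{prop}

\begin{proof}
Put $\Pi_t=\Delta(t)^2\Delta(t+d)^2\leq H^C$ and $\ell_N=\lcm(1,\dots,N)\leq e^{CN}$. By Lemma~\ref{lem:eisenstein}, each $\varepsilon_k(t+\Pi_ty)$ is a unit of $\OO_L\ps y$. Hence the derivative of $\lambda_{k,t}(\Pi_ty)$ lies in $\OO_L\ps y$, and $\ell_N\lambda_{k,t}(\Pi_ty)$ is integral modulo $y^N$. It follows that the row $(t,l)$ becomes integral after multiplication by $\Pi_t^N\ell_N^{ms}$. Let $Q$ be the product of these numbers over the rows of $\mathcal D$. Then $\log Q\leq CJsN\log H$.

An automorphism of $L$ permutes the series $\theta_j(t+y)$, because they are the roots of $F(t+y,x)$. The same holds with $t+d$ in place of $t$. So every conjugate of $\lambda_{k,t}$ is a linear combination, with bounded coefficients, of the primitives of the $v_{ij}(t+y)$ or of the $v_{ij}(t+d+y)$ that vanish at $y=0$. By \eqref{eq:v} it is holomorphic and bounded by $C$ for $|y|\leq1$. Cauchy's inequality bounds every conjugate of every entry by $(H+1)^{sN}H^sC^{ms}$. The minor has $J!\leq J^J$ terms, and $\log J\leq CsN$. This proves the bound.
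\end{proof}

\subsection{The Rank Modulo Exceptional Primes}

Let $p\geq N$ be a prime that does not divide $2\gamma$ or any $\Delta(t)\Delta(t+d)$ with $t\in\mathcal T$. Then $p$ is unramified in $L$. Let $\pp$ be a prime of $L$ above $p$, and use it to embed $\OO_L$ into $\Our$. By Lemma~\ref{lem:eisenstein}, the series $\theta_j(t+y)$ and $\theta_j(t+d+y)$ lie in $\Our\ps y$.

The logarithm of a series in $1+y\Our\ps y$ has integral coefficients in degrees less than $p$. In particular, the entries of $\mathcal M$ are $\pp$-integral. We shall compute in the ring
\[
S=\Fpb[y]/(y^p).
\]
For an integer $t$, let $\eta_t$ be the polynomial $((t+y)^p-t)/p$ with its term $y^p/p$ removed. It has integer coefficients.

\subsubsection{An Expansion of the Fermat Quotient}

\begin{lem}\label{lem:expansion}
There are polynomials $V_i,\Lambda_i\in\Z[z,x]$, of total degree at most $C$ and $Cp$ respectively, with the following properties. We have $V_i(z,\theta_j)=\Delta v_{ij}$. For every $t$ in $\mathcal T$ or $\mathcal T+d$, and with $z=t+y$, we have in $S$
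\begin{equation}\label{eq:expansion}
\Delta(z)^p\,q_p(u_{ij}(t))=\Lambda_i(z,\theta_j(z))-\Delta(z)^p\log\frac{u_{ij}(z)}{u_{ij}(t)}+\eta_t\,V_i(z,\theta_j(z))^p.
\end{equation}
\end{lem}

\begin{proof}
We drop the indices $i$ and $j$. Choose $\tilde u,\tilde F\in\Z[z,x]$ with $\tilde uu\equiv1$ and $\tilde FF_x\equiv\Delta$ modulo $F$. For $h\in\Z[z,x]$ put $G_h=(h^p-h(z^p,x^p))/p\in\Z[z,x]$. We take
\[
V=\tilde u\,(\Delta u_z-u_xF_z\tilde F),\qquad\Lambda=\tilde u^p\,(\Delta^pG_u-G_Fu_x^p\tilde F^p).
\]
The degree bounds are clear, and the formula for $V(z,\theta)$ follows from $\theta'=-F_z/F_x$.

Let $\tilde S=(\Our/p^2)[y]/(y^p)$, and define
\[
\phi\colon\Our\ps y\to\tilde S,\qquad\phi(h)=\sigma(h(0))+p\eta_t\,\sigma(h'(0)).
\]
This is a ring homomorphism. It satisfies $\phi(z)=z^p$, and $\phi(h)\equiv h^p$ modulo $p$ for all $h$. We compute the quotient $U^p/\phi(U)\in\tilde S$ in two ways, where $U=u(z,\theta(z))\in\Our\ps y^\times$.

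First, write $\phi(\theta)=\theta^p-p\xi$. For $h\in\Z[z,x]$, with all polynomials evaluated at $(z,\theta)$, Taylor's formula gives
\[
\phi(h)=h(z^p,\theta^p-p\xi)=h^p-p\,(G_h+\xi h_x^p).
\]
The choice $h=F$ shows that $\xi=-G_F/F_x^p$ in $S$. The choice $h=u$ then gives
\[
U^p/\phi(U)=1+p\,\Lambda/\Delta^p.
\]

Second, let $\lambda=\log(U/U(0))$. Modulo $y^p$ we have $U^p=U(0)^p\sum_{k<p}(p\lambda)^k/k!$, so $U^p=U(0)^p(1+p\lambda)$ in $\tilde S$. Moreover $\phi(U)=\sigma(U(0))\,(1+p\eta_t\,\sigma(v(t)))$, and $\sigma(v(t))=v(z)^p$ in $S$. Hence
\[
U^p/\phi(U)=1+p\,\big(q_p(U(0))+\lambda-\eta_tv^p\big).
\]
Comparing the two expressions proves \eqref{eq:expansion}.
\end{proof}

\subsubsection{Elimination}

Let $\mathcal T_p$ be the set of $t\in\mathcal T$ such that $p$ is exceptional for both $t$ and $t+d$.

\begin{prop}\label{prop:modp}
Suppose that $p\geq N$ and that $p$ is sufficiently large in terms of $H$. Then the rows $(t,l)$ of $\mathcal M$ with $t\in\mathcal T_p$ have rank at most $C_2s^mp$ modulo $\pp$.
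\end{prop}

\begin{proof}
Let $\mathcal R=\Z[z,x_1,\dots,x_r,x_1^+,\dots,x_r^+]$. For $t\in\mathcal T$ define a homomorphism $\ev_t\colon\mathcal R[Y]\to S$ by
\[
z\mapsto t+y,\qquad x_j\mapsto\theta_j(t+y),\qquad x_j^+\mapsto\theta_j(t+d+y),\qquad Y_k\mapsto\lambda_{k,t}(y).
\]
The polynomial
\[
E=\frac{(z+d)^p-z^p-d}{p}
\]
has integer coefficients and satisfies $\eta_{t+d}=\eta_t+\ev_t(E)$ in $S$ for every $t$. Consider the following two determinants of size $r$, which are polynomials in a new variable $T$ over $\mathcal R[Y]$:
\begin{align*}
\Phi&=\det\Big(\Lambda_i(z,x_j)-\Delta(z)^p\sum_{k\leq f}c_{ijk}Y_k+T\,V_i(z,x_j)^p\Big),\\
\Phi^+&=\det\Big(\Lambda_i(z+d,x_j^+)-\Delta(z+d)^p\sum_{k\leq f}c_{ijk}Y_{f+k}+(T+E)\,V_i(z+d,x_j^+)^p\Big).
\end{align*}
Let $t\in\mathcal T_p$. By \eqref{eq:c}, \eqref{eq:expansion} and Lemma~\ref{lem:minor}, both determinants vanish when we apply $\ev_t$ and put $T=\eta_t$. Let $\Psi\in\mathcal R[Y]$ be their resultant in $T$, that is, the Sylvester determinant for two polynomials of degree $r$. It lies in the ideal generated by $\Phi$ and $\Phi^+$, so
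\begin{equation}\label{eq:relation}
\ev_t(\Psi)=0\qquad\text{for all }t\in\mathcal T_p.
\end{equation}
The polynomial $\Psi$ does not depend on $t$. It has degree at most $C$ in $Y$, and total degree at most $Cp$ in the variables of $\mathcal R$.

Next we find the leading coefficient of $\Psi$ in $Y_1$. Write $\Phi=\sum_i\Phi_iT^i$ and $\Phi^+=\sum_i\Phi_i^+T^i$. The $\Phi_i^+$ do not involve $Y_1$, and $\Phi_i$ has degree at most $r-i$ in $Y_1$. The coefficient of $Y_1^r$ in $\Phi_0$ is $\pm\gamma\Delta(z)^{pr}$. The resultant is homogeneous of degree $r$ in $\Phi_0,\dots,\Phi_r$, and the monomial $\Phi_0^r$ occurs in it with coefficient $\pm(\Phi_r^+)^r$. Therefore $\Psi$ has degree at most $r^2$ in $Y_1$, and the coefficient of $Y_1^{r^2}$ is
\[
\kappa=\pm\big(\gamma\Delta(z)^{pr}\big)^r\det\big(V_i(z+d,x_j^+)^p\big)^r\in\mathcal R.
\]
By \eqref{eq:v}, the algebraic integer
\[
\det\big(V_i(t+d,\theta_j(t+d))\big)=\Delta(t+d)^r\det\big(v_{ij}(t+d)\big)
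\]
is not zero. There are finitely many such numbers for a given $H$, and we take $p$ so large that it divides none of their norms. Then $\ev_t(\kappa)$ is a unit of $S$ for every $t\in\mathcal T$.

Now we bound the rank. We have $\ev_t(z^p)=t$. Hence the column $(a,b,\alpha)$, reduced modulo $\pp$ and restricted to the rows in question, is obtained by truncating the vector
\begin{equation}\label{eq:vector}
\big(\ev_t(z^{a+pb}Y^\alpha)\big)_{t\in\mathcal T_p}\in S^{\mathcal T_p}
\end{equation}
modulo $y^N$. Note that $a+pb<2sp$, since $N\leq p$. Multiplication by $(\ev_t(\kappa^s))_t$ is a linear automorphism of $S^{\mathcal T_p}$, so it does not change the dimension of the span of the vectors \eqref{eq:vector}.

Divide $\kappa^sz^{a+pb}Y^\alpha$ by $\Psi$ as a polynomial in $Y_1$. This takes fewer than $s$ steps. The remainder has degree less than $r^2$ in $Y_1$, degree at most $Cs$ in each of $Y_2,\dots,Y_m$, and total degree at most $Csp$ in the variables of $\mathcal R$. Then reduce it modulo the polynomials $F(z,x_j)$ and $F(z+d,x_j^+)$. The result has degree less than $n$ in each $x_j$ and $x_j^+$. Its degree in $z$ is at most $Csp$, because these reductions do not raise the weighted degree for which $z$ has weight $1$ and the $x_j,x_j^+$ have weight equal to the total degree of $F$.

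By \eqref{eq:relation}, neither operation changes the image under $\ev_t$ for $t\in\mathcal T_p$. So the vectors \eqref{eq:vector} span a space whose dimension is at most the number of remaining monomials, which is at most
\[
r^2\,(Cs+1)^{m-1}\,n^{2r}\,(Csp+1)\leq C_2s^mp.\qedhere
\]
\end{proof}

\subsection{Choice of the Parameters}

It remains to compare Propositions~\ref{prop:size} and~\ref{prop:modp}.

\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
Choose $C_3\geq2$ with $C_3>8C_1C_2$ and $C_3^2\geq24C_2$, and set
\[
s=\big\lceil C_3\,\delta^{-2}\log H\big\rceil,\qquad N=\Big\lceil\frac{4C_2X}{\delta s^2}\Big\rceil.
\]
We claim that, for large $X$, there are fewer than $M=(\nu+1)s^{m+2}$ integers $t\in[t_0+2,H]$ with $\beta_X(t,d)\geq\delta$. This suffices, because $m\leq2r^2$.

For a given $H$ there are only finitely many choices of $d$ and $\mathcal T$. If the claim fails, there are thus an admissible $d\leq H$ and a set $\mathcal T$ of $M$ such integers that work for arbitrarily large $X$. We let $X$ tend to infinity through these values, keeping $H$, $\delta$, $s$, $d$ and $\mathcal T$ fixed. Then $N$ tends to infinity as well. So for large $X$, Proposition~\ref{prop:rank} provides a non-zero $J\times J$ minor $\mathcal D$, and Proposition~\ref{prop:modp} applies to all primes $p>N$.

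We have $N/X\to4C_2/(\delta s^2)\leq\delta/6$. By the prime number theorem, $\pi(N)\leq\delta\pi(X)/4$ for large $X$. Hence every $t\in\mathcal T$ belongs to $\mathcal T_p$ for at least $3\delta\pi(X)/4$ primes $p\in(N,X]$. Let $J_p$ be the number of rows $(t,l)$ of $\mathcal D$ with $t\in\mathcal T_p$. Summing over the rows gives
\begin{equation}\label{eq:Jp}
\sum_{N<p\leq X}J_p\geq\tfrac34\,\delta J\pi(X).
\end{equation}

For $N<p\leq X$, these $J_p$ rows have rank at most $C_2s^mX\leq\delta J/4$ modulo every prime $\pp$ above $p$. The matrix of $\mathcal D$ is $\pp$-integral, and the valuation of its determinant is at least its corank modulo $\pp$. Since $p$ is unramified in $L$, it follows that $p^{k_p}$ divides $Q\mathcal D$ in $\OO_L$ for an integer $k_p\geq\max(0,J_p-\delta J/4)$. By \eqref{eq:Jp},
\[
\sum_{N<p\leq X}k_p\geq\tfrac12\,\delta J\pi(X).
\]

The number $Q\mathcal D/\prod_pp^{k_p}$ is a non-zero algebraic integer, so one of its conjugates has absolute value at least $1$. Together with Proposition~\ref{prop:size}, this yields
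\[
\tfrac12\,\delta J\,\pi(X)\log N\leq C_1JsN\log H.
\]
Divide by $JX$ and let $X\to\infty$. Since $\pi(X)\log N/X\to1$, we find
\[
\frac\delta2\leq\frac{4C_1C_2\log H}{\delta s}.
\]
This says that $s\leq8C_1C_2\,\delta^{-2}\log H$, contrary to the choice of $s$.
\end{proof}

\begin{rem}
The exponent $1/2$ in Theorem~\ref{thm:family}(2) comes from the use of pairs. Proposition~\ref{prop:pairs} puts no restriction on a set of parameters whose differences are all distinct, and such a subset of $[1,H]$ can have about $H^{1/2}$ elements. Likewise, different parameters could have their exceptional primes concentrated in different ranges. This is why Theorem~\ref{thm:fields} is stated with the upper density.
\end{rem}

\section{Families of Every Signature}\label{sec:families}

\subsection{The Construction}

The units below are obtained as in \cite{ABC56}, by factoring $F+1$.

\begin{prop}\label{prop:families}
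Let $r=r_1+r_2-1\geq1$ and $n=r_1+2r_2$. There is a non-degenerate family of degree $n$ with $r$ units that has the following properties.
\begin{enumerate}[(1)]
\itemsep0em
\item For all large $t$, the polynomial $F(t,x)$ has exactly $r_1$ real roots.
\item The Galois group of $F$ over $\Q(z)$ is $S_n$.
\item A given number field $K$ is isomorphic to $A_t\otimes\Q$ for only $O_K((\log H)^r)$ integers $1\leq t\leq H$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $e=1$ if $r_1\geq1$, and $e=2$ if $r_1=0$. For $1\leq i\leq r$ put $h_i=x-i$ if $i<r_1$, and $h_i=(x-i)^2+1$ otherwise. The product $h=h_1\cdots h_r$ has degree $n-e$. The $e$-th powers of its roots are non-zero and pairwise distinct. For a large integer $b$ set
\[
u_i(x)=b^{\deg h_i}h_i(x/b),\qquad g=u_1\cdots u_r,\qquad F=(x^e+z)\,g(x)-1.
\]
The $u_i$ are units modulo $F$.

As $z\to+\infty$, there is for each root $\rho$ of $g$ a root $\theta$ of $F$ with $\theta-\rho\sim1/(g'(\rho)z)$. The remaining $e$ roots are asymptotic to the $e$-th roots of $-z$. This shows that $\Delta\neq0$, and it proves (1). If $\rho$ is a root of $u_i$, then $u_i(\theta)$ has exponent $-1$ and the other units have exponent $0$. So $(e_{ij})$ contains the negative of an identity matrix of size $r$, and the family is non-degenerate.

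For (2), note that $F=0$ means $z=1/g(x)-x^e$. The monodromy group of this rational function of degree $n$ is transitive, and is generated by loops around the finite critical values. A transitive group generated by transpositions is $S_n$. It is therefore enough to show that the critical points other than poles are simple and have distinct critical values.

With $x=bw$ and $\tau=b^{-n}$, the function becomes $b^e(\tau/h(w)-w^e)$. Its critical points other than poles are the $2(n-e)+e-1$ roots of $ew^{e-1}h^2+\tau h'$. As $\tau\to0$, each root $\rho$ of $h$ gives two of them,
\[
w=\rho\pm c_\rho\tau^{1/2}+O(\tau),\qquad c_\rho^2=-\frac1{e\rho^{e-1}h'(\rho)}.
\]
At these points $\tau/h(w)-w^e$ equals $-\rho^e\mp2e\rho^{e-1}c_\rho\tau^{1/2}+O(\tau)$. If $e=2$ there is one more root $w=O(\tau)$, where the value is $O(\tau)$. We have found all the roots, and their critical values are distinct once $b$ is large.

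For (3), by (1) we may assume that $K$ has unit rank $r$. If $\theta\in K$ is a root of $F(t,x)$ with $1\leq t\leq H$, then $u_1(\theta)$ is a unit whose conjugates are $O(H^2)$. By Dirichlet's unit theorem, $K$ has $O_K((\log H)^r)$ such units. Each leaves at most two choices for $\theta$, and $\theta$ determines $t$.
\end{proof}

\subsection{Examples}

\begin{ex}[Non-Galois cubic fields]
Let $F=x(x-1)(x-z)-1$, with $u_1=x$ and $u_2=x-1$. The roots near $0$ and $1$ show that this family is non-degenerate. Its discriminant is $\Delta(t)=(t^2-3t-1)^2-32$, which is positive and not a square for $t\geq6$. For these $t$ the polynomial has no rational root, so it defines a totally real cubic field with group $S_3$. Theorem~\ref{thm:family}(2) with $r=2$ and $\delta=0.01$, together with Proposition~\ref{prop:criterion}, gives the statement following Theorem~\ref{thm:fields}.
\end{ex}

\begin{ex}[Cyclic cubic fields]
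Shanks's polynomial $F=x^3-zx^2-(z+3)x-1$ has the units $x$ and $x+1$ \cite{Sha74}. Their rows of exponents are $(1,-1,0)$ and $(1,0,-1)$, so the family is non-degenerate. Leopoldt's conjecture has long been known for these cyclic fields \cite{Bru67}. By Theorem~\ref{thm:family}, all but $O(H^{1/2}(\log H)^5)$ of those with $1\leq t\leq H$ are moreover $p$-rational for infinitely many $p$.
\end{ex}

\begin{ex}[Split primes]
A set of primes of upper density at least $1-\epsilon$ has infinite intersection with every set of primes of density greater than $\epsilon$. Take $\epsilon<1/n!$ in Theorem~\ref{thm:fields}. By Chebotarev's density theorem, the resulting fields are $p$-rational for infinitely many primes of each possible splitting type, including the primes that split completely.
\end{ex}

\end{document}
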